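\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BMOA}{\mathrm{BMOA}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\med}{med}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Interpolation of Hardy spaces in several variables]{Interpolation of Hardy spaces in several variables at the endpoint $p=\infty$}
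\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Jones, the Hardy spaces on the disc interpolate up to $H^\infty$. For the real method this is known to extend to the ball and to the bidisc, while higher polydiscs have remained open. We prove that it fails on the polydisc in every dimension $n\geq4$. In particular, $(H^1,H^\infty)$ is not $K$-closed there. For the complex method it fails in every dimension $n\geq2$, on the polydisc and on the ball. In the opposite direction, we obtain Calder\'on--Mityagin couples in any number of variables once analyticity is dropped or $H^\infty$ is replaced by $\BMOA$. The proofs rest on discrete descriptions in which rectangles are replaced by large subsets. The real method on the tridisc remains open.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Haardt}, Haardt studies tent spaces by recording one number for each Whitney box. This turns a tent space into one of the sequence spaces of Frazier and Jawerth \cite{FJ}, with an integrability index $p$ and a fine index $q$. In these sequence spaces every cube may be replaced by a subset of proportional measure, and medians provide good choices of such subsets. One outcome is that, for fixed $q$, the scale interpolates in $p$ up to and including $p=\infty$. We apply this method to a problem that is not considered in \cite{Haardt}: the extension of Jones's interpolation theorem to several complex variables.

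Let $0<p_0<\infty$ and $0<\theta<1$, and define $p$ by
\begin{equation}\label{eq:p}
 \frac1p=\frac{1-\theta}{p_0}.
\end{equation}
Jones \cite{Jones1} proved that the Hardy spaces on the unit disc satisfy
\begin{align}
 (H^{p_0},H^\infty)_{\theta,p}&=H^p,\label{eq:real}\\
 [H^{p_0},H^\infty]_{\theta}&=H^p,\label{eq:complex}
\end{align}
where we take $p_0\geq1$ whenever the complex method is used. The difficulty lies in the endpoint $H^\infty$, since the Riesz projection is unbounded on $L^\infty$. We show that neither identity holds on polydiscs of high dimension.

\subsection{One variable and several variables}

Jones's theorem has three forms. For each of them we recall what is known in several variables and then state what is proved here.

\subsubsection{Real interpolation}
Following Pisier \cite{Pisier}, the couple $(H^{p_0},H^{p_1})$ is called \emph{$K$-closed} if
\[
 K(t,f;H^{p_0},H^{p_1})\lesssim K(t,f;L^{p_0},L^{p_1})
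\]
for all $t>0$ and all $f\in H^{p_0}+H^{p_1}$. For $p_1=\infty$ this implies \eqref{eq:real}. Beyond the disc, $K$-closedness is known for
\begin{itemize}
 \item $(H^1,H^\infty)$ on the ball $\B_n$, by Bourgain \cite{Bourgain},
 \item $(H^1,H^{p_1})$ with $p_1<\infty$ on every polydisc $\D^n$, by Xu \cite{Xu},
 \item $(H^1,H^\infty)$ on the bidisc $\D^2$, by Kislyakov and Xu \cite{KX}.
\end{itemize}
As far as we know, both $K$-closedness and \eqref{eq:real} have since been open on $\D^n$ for every $n\geq3$; see the survey \cite{Kislyakov} and the later work \cite{KZ}. Our main result is a negative answer for all $n\geq4$. In these dimensions,
\begin{enumerate}[label=(\roman*)]
 \item $H^p\not\subset(H^{p_0},H^\infty)_{\theta,\infty}$ for all $p_0>0$ and all $\theta$, so that \eqref{eq:real} and $K$-closedness fail,
 \item if $p_0>1$, then $(H^{p_0},H^\infty)_{\theta,\infty}$ does not contain $H^s$ for any $s<\infty$,
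\end{enumerate}
see Theorems~\ref{thm:real} and~\ref{thm:flat}. We do not settle the case $n=3$.

\subsubsection{Complex interpolation}
On the disc, Pisier \cite{Pisier} derives \eqref{eq:complex} from a vector-valued form of $K$-closedness. One might therefore expect \eqref{eq:complex} on the ball and on the bidisc. Theorem~\ref{thm:complex} shows instead that
\[
 H^p\not\subset[H^{p_0},H^\infty]^{\theta}\qquad\text{on $\D^n$ and on $\B_n$, for every $n\geq2$.}
\]
Here $[\cdot,\cdot]^\theta$ is the larger of Calder\'on's two complex methods. Hence \eqref{eq:complex} holds on $\D^n$ or $\B_n$ if and only if $n=1$. The closest earlier result that we know is due to Curc\u{a} \cite{Curca}, who disproved the analogous identity for Sobolev spaces with endpoint $W^{l,\infty}$.

\subsubsection{Calder\'on--Mityagin couples}
A Banach couple is a \emph{Calder\'on--Mityagin couple} if, whenever $K(t,f')\leq K(t,f)$ for all $t>0$, some linear operator that is bounded on both spaces maps $f$ to $f'$. The $K$-functional then determines all interpolation spaces. Jones \cite{Jones2} proved this property for $(H^1,H^\infty)$ in one variable, and Sharpley \cite{Sharpley} proved it for the real Hardy space and $L^\infty$ on the line. By Theorem~\ref{thm:complex}, it fails for $(H^{p_0},H^\infty)$ as soon as $n\geq2$.

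Let $\cH^1$ and $\BMO$ be the real-variable product spaces on $\T^n$ of Chang and Fefferman \cite{CF1,CF2}. Their real interpolation spaces are studied in \cite{CF2,Lin}, but we are not aware of a description of all interpolation spaces when $n\geq2$. We prove in Theorem~\ref{thm:CM} and Corollary~\ref{cor:BMOA} that
\[
 (\cH^1,L^\infty),\qquad (L^1,\BMO),\qquad (\cH^1,\BMO),\qquad (H^1,\BMOA)
\]
are Calder\'on--Mityagin couples for every $n$. So the failures above need analyticity and boundedness together.

\subsection{Roadmap and methods}

Section~\ref{sec:discrete} contains the discrete descriptions. Section~\ref{sec:failure} uses them for the negative results and Section~\ref{sec:CM} for the positive ones.

\subsubsection*{Failure of interpolation}
We restrict a holomorphic function to a diagonal and record its size on Whitney boxes, as in \cite[Sec.~3.2]{Haardt}. Disjoint large subsets show that the resulting sequence has fine index $p$ if the function is in $H^p$. If the function is bounded, the fine index is $2$. The complex method detects this mismatch at once. The real method detects it only if many scales carry the same weight, and this happens when there are two diagonals. The basic example on $\D^4$ is
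\[
 f=\sum_{j+k=N}b_j(z_1,w_1)\,b_k(z_2,w_2),\qquad b_j(z,w)=2^{-j}\sum_{a=0}^{2^j-1}z^aw^{2^j-1-a}.
\]
Its terms are bumps on rectangles of equal area with little overlap, so $f$ is easy to truncate in $L^2$. However, all terms have modulus one on the diagonal $z=w$, and a holomorphic perturbation that is small in $H^2$ cannot remove them there.

The restriction of Hardy spaces to the diagonal is classical \cite{DS,HO}. The idea of disproving an interpolation identity by means of a trace is taken from \cite{Curca}, and playing an integrability index against a fine index goes back to Cwikel \cite{Cwikel}.

\subsubsection*{Calder\'on--Mityagin couples}
Medians and large subsets allow us to lift a function in product $\BMO$ to a bounded $\ell^2$-valued function, with control of its $L^2$ norm. The lifted functions can be cut pointwise. We use this to give the pieces of a decomposition bounded overlap, which is also the aim of the constructions in \cite{JJ,Jones2}. The separation argument that produces the large subsets is in the spirit of Dor's theorem, see \cite{Hanninen}. The discretization of the $K$-functional is standard, see \cite{BK}.

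\subsection{Notation}
We write $\N=\{1,2,\dots\}$, $\T=\mathbb R/\Z$ and $e(x)=e^{2\pi ix}$. For $x\in\T$, $|x|$ is the distance to $\Z$. For $k\in\N^m$ we put $|k|=k_1+\dots+k_m$. Tori and spheres carry their invariant probability measures, and $\|\cdot\|_s$ is the corresponding $L^s$ (quasi-)norm. Hardy spaces are identified with spaces of boundary values. For a couple $(X_0,X_1)$,
\[
 K(t,f;X_0,X_1)=\inf\{\|f_0\|_{X_0}+t\|f_1\|_{X_1}:f=f_0+f_1\},
\]
and $\|f\|_{(X_0,X_1)_{\theta,\infty}}=\sup_{t>0}t^{-\theta}K(t,f;X_0,X_1)$. We refer to \cite{BL} for interpolation theory. The constants implicit in $\lesssim$ and $\simeq$ may depend on dimensions and exponents, and on the integer $L$ introduced below.

\section{Discrete descriptions}\label{sec:discrete}

This section has two independent parts. The first describes traces of holomorphic functions, and the second lifts product $\BMO$ to a space of bounded functions.

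\subsection{Traces of holomorphic functions}

Fix $m\in\N$. We write the points of $\D^{2m}$ as $(z,w)$ with $z,w\in\D^m$, and we put $\tr h(z)=h(z,z)$. The boundary torus is parametrized by $(e(y+x),e(y))$ with $x,y\in\T^m$, where $e$ acts on each coordinate. For $k\in\N^m$ let
\begin{align*}
 R_k&=\{x\in\T^m:|x_i|\leq2^{-k_i}\text{ for all }i\},\\
 E_k&=\{x\in\T^m:2^{-k_i-1}<|x_i|\leq2^{-k_i}\text{ for all }i\}.
\end{align*}
All rectangles $R_k$ contain the origin. Their large subsets $E_k$ partition $\T^m$ up to a null set, and $|E_k|=2^{-|k|}=2^{-m}|R_k|$.

For $h$ holomorphic on $\D^{2m}$ and $y\in\T^m$ define
\[
 G_kh(y)=2^{-|k|}(\partial_1\cdots\partial_m\tr h)\big((1-2^{-k_1})e(y_1),\dots,(1-2^{-k_m})e(y_m)\big).
\]
If $\tr h=\sum_\nu c_\nu z^\nu$, then
\begin{equation}\label{eq:G}
 G_kh(y)=\sum_{\nu\in\N^m}c_\nu\prod_{i=1}^m\mu(k_i,\nu_i)\,e((\nu_i-1)y_i),
\end{equation}
where, for $j,l\in\N$,
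\begin{equation}\label{eq:mu}
 \mu(j,l)=2^{-j}l(1-2^{-j})^{l-1}\leq2\cdot2^{-j}l\exp(-2^{-j}l).
\end{equation}

\begin{proposition}\label{prop:trace}
Let $0<s<\infty$. For $h$ holomorphic on $\D^{2m}$ we have
\begin{align}
 \sum_{k\in\N^m}2^{-|k|}\|G_kh\|_s^s&\lesssim\|h\|_{H^s}^s,\label{eq:trace-s}\\
 \sum_{k\in\N^m}\|G_kh\|_2^2&\lesssim\|h\|_{H^\infty}^2.\label{eq:trace-inf}
\end{align}
\end{proposition}

\begin{proof}
\step{Step 1: Proof of \eqref{eq:trace-s}.}
For $\xi\in\T^{2m}$ let $h^*(\xi)$ be the supremum of $|h(\zeta)|$ over all $\zeta\in\D^{2m}$ with $|\zeta_i-e(\xi_i)|\leq16(1-|\zeta_i|)$ for all $i$. The nontangential maximal theorem \cite[Ch.~XVII]{Zygmund} states that $\|h^*\|_s\lesssim\|h\|_{H^s}$.

By Cauchy's estimate, $|G_kh(y)|\leq2^m\sup|h(\zeta,\zeta)|$, where $\zeta$ ranges over the polydisc
\[
 |\zeta_i-(1-2^{-k_i})e(y_i)|\leq2^{-k_i-1}\qquad(i=1,\dots,m).
\]
For such $\zeta$ we have $1-|\zeta_i|\geq2^{-k_i-1}$. If $x\in R_k$, then $\zeta_i$ lies within $8\cdot2^{-k_i}$ of both $e(y_i)$ and $e(y_i+x_i)$. Hence
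\[
 |G_kh(y)|\leq2^mh^*(y+x,y)\qquad(x\in R_k).
\]
We integrate the $s$-th power over $x\in E_k$ and $y\in\T^m$. Since the sets $E_k$ are disjoint, summation in $k$ gives \eqref{eq:trace-s}.

\step{Step 2: Proof of \eqref{eq:trace-inf}.}
By \eqref{eq:mu}, we have $\sum_j\mu(j,l)^2\lesssim1$ uniformly in $l$. So \eqref{eq:G} and Parseval's identity yield
\[
 \sum_k\|G_kh\|_2^2\lesssim\sum_\nu|c_\nu|^2=\|\tr h\|_{H^2(\D^m)}^2\leq\|h\|_{H^\infty}^2.\qedhere
\]
\end{proof}

Next we extend monomials off the diagonal. Fix $L\in\N$. For $j\in\N$ put $l_j=L(2^j-1)$, and for $k\in\N^m$ define
\[
 B_k(z,w)=\prod_{i=1}^m\Big(2^{-k_i}\sum_{a=0}^{2^{k_i}-1}z_i^aw_i^{2^{k_i}-1-a}\Big)^L.
\]
Then $\|B_k\|_\infty=1$ and $\tr B_k=z_1^{l_{k_1}}\cdots z_m^{l_{k_m}}$. From the formula and the bound in \eqref{eq:mu} we get
\begin{equation}\label{eq:mu2}
 \mu(j,l_j)\geq L\exp(-L),\qquad\sum_{j'\in\N}\mu(j,l_{j'})\lesssim1\qquad(j\in\N).
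\end{equation}

\begin{proposition}\label{prop:synthesis}
Let $1/L<s<\infty$. For every finitely supported sequence $(a_k)$,
\[
 \Big\|\sum_{k\in\N^m}a_kB_k\Big\|_s^s\lesssim\sum_{k\in\N^m}2^{-|k|}|a_k|^s.
\]
\end{proposition}

\begin{proof}
We have $|\sum_{0\leq a<A}e(ax)|\leq\min\{A,(2|x|)^{-1}\}$. Therefore
\[
 |B_k(e(y+x),e(y))|\leq\prod_{i=1}^m2^{-L(k_i-j_i)_+}\qquad(x\in E_j,\ j\in\N^m).
\]
Put $\gamma(d)=\prod_i2^{d_i/s-L(d_i)_+}$ for $d\in\Z^m$. Integration over each $E_j$ gives
\[
 \Big\|\sum_ka_kB_k\Big\|_s^s\leq\sum_j\Big(\sum_k2^{-|k|/s}|a_k|\,\gamma(k-j)\Big)^s.
\]
As $L>1/s$, the sequence $\gamma$ belongs to $\ell^{\min\{1,s\}}(\Z^m)$. So convolution with $\gamma$ is bounded on $\ell^s(\Z^m)$.
\end{proof}

For the complex method a single diagonal is enough, and the ball can be treated at the same time.

\begin{proposition}\label{prop:one}
Let $n\geq2$ and $\Omega\in\{\D^n,\B_n\}$. There are $\sigma>0$, polynomials $P_k$ with $\|P_k\|_\infty=1$, and linear functionals $\Lambda_k$ with $\Lambda_kP_j=\delta_{jk}$ for $j,k\in\N$, such that for $1\leq s<\infty$,
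\begin{gather}
 \sum_k2^{-\sigma k}|\Lambda_kh|^s\lesssim\|h\|_{H^s(\Omega)}^s,\qquad
 \sum_k|\Lambda_kh|^2\leq\|h\|_{H^\infty(\Omega)}^2,\label{eq:Lambda}\\
 \Big\|\sum_ka_kP_k\Big\|_{H^s(\Omega)}^s\lesssim\sum_k2^{-\sigma k}|a_k|^s.\label{eq:P}
\end{gather}
\end{proposition}

\begin{proof}
In both cases $\Lambda_kh$ will be a Taylor coefficient of the restriction of $h$ to a disc. So the second estimate in \eqref{eq:Lambda} is Bessel's inequality.

\step{Case 1: $\Omega=\D^n$.}
Take $m=1$, $L=2$, $\sigma=1$ and $P_k=B_k(z_1,z_2)$. Let $\Lambda_kh$ be the coefficient of $z^{l_k}$ in $h(z,z,0,\dots,0)$. Setting variables equal to zero is a contraction on every $H^s$, so we may assume $n=2$. By \eqref{eq:G} and \eqref{eq:mu2}, we have $|\Lambda_kh|\lesssim\|G_kh\|_1$. Now Propositions~\ref{prop:trace} and~\ref{prop:synthesis} apply.

\step{Case 2: $\Omega=\B_n$.}
Take $\sigma=n-1$ and $P_k=z_1^{2^k}$. Let $\Lambda_kh$ be the coefficient of $z^{2^k}$ in $h(z,0,\dots,0)$. We have
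\[
 \int_\D|h(z,0,\dots,0)|^s(1-|z|^2)^{n-2}\,dA(z)\lesssim\|h\|_{H^s(\B_n)}^s,
\]
and the two sides are comparable if $h$ depends only on $z_1$; see \cite[1.4.4 and 7.2.4]{Rudin}. The annuli $1-2^{1-j}\leq|z|<1-2^{-j}$, $j\in\N$, partition $\D$ and have weighted measure $\simeq2^{-\sigma j}$. On each circle in the annulus with index $k+1$, the $L^s$ mean of $h(\cdot,0,\dots,0)$ is at least $|\Lambda_kh|/4$. This gives the first estimate in \eqref{eq:Lambda}. On the annulus with index $j$ we have $|P_k|\leq\exp(-2^{k-j})$. Hence \eqref{eq:P} follows as in Proposition~\ref{prop:synthesis}, with $\gamma(d)=2^{\sigma d/s}\exp(-2^d)$.
\end{proof}

\subsection{Lifting of product BMO}\label{subsec:BMO}

Let $(\psi_R)$ be the $n$-fold tensor product of the real periodic Meyer wavelet basis, normalized by $\|\psi_R\|_2^2=|R|$. It is indexed by dyadic rectangles $R\subset\T^n$. In each factor the full circle is listed twice, once for the constant function. For $f\in L^1(\T^n)$ put
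\[
 s_R(f)=\frac1{|R|}\int f\psi_R,\qquad Sf=\Big(\sum_R|s_R(f)|^2\one_R\Big)^{1/2}.
\]
We use the following facts from \cite{CF1,CF2,Meyer}. First, $\|Sf\|_s\simeq\|f\|_s$ for $1<s<\infty$. Second, the space $\cH^1$ of integrable functions with integrable iterated conjugate functions has the equivalent norm $\|Sf\|_1$, and trigonometric polynomials are dense in it. Third, its dual space is $\BMO$, with norm
\[
 \|f\|_{\BMO}=\sup_U\Big(\frac1{|U|}\sum_{R\subset U}|s_R(f)|^2|R|\Big)^{1/2},
\]
where $U$ ranges over all unions of dyadic rectangles. In particular,
\[
 L^\infty\hookrightarrow\BMO\hookrightarrow L^2\hookrightarrow\cH^1\hookrightarrow L^1.
\]
We denote by $\cM$ the dyadic strong maximal operator, which is bounded on $L^2$.

The next lemma replaces rectangles by large subsets, in a fractional form that needs no tree structure.

\begin{lemma}\label{lem:large}
Let $c_R\geq0$ satisfy $\sum_{R\subset U}c_R|R|\leq|U|$ for every union $U$ of dyadic rectangles. Then there are functions $\chi_R$ such that
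\begin{equation}\label{eq:chi}
 0\leq\chi_R\leq2\cdot\one_R,\qquad\int\chi_R=|R|,
\end{equation}
and $\sum_Rc_R\chi_R\leq C_1$ almost everywhere, where $C_1=4\|\cM\|_{L^2\to L^2}^2$.
\end{lemma}

\begin{proof}
\step{Step 1: The estimate against one weight.}
Let $0\leq v\in L^2$. Define
\[
 \med_Rv=\inf\big\{\lambda\geq0:|R\cap\{v>\lambda\}|\leq|R|/2\big\}
\]
and $E_R=R\cap\{v\leq\med_Rv\}$. Then $|E_R|\geq|R|/2$, so $\chi_R=|R||E_R|^{-1}\one_{E_R}$ satisfies \eqref{eq:chi}. If $\med_Rv>\lambda$, then $R$ is contained in $U_\lambda=\{\cM\one_{\{v>\lambda\}}>1/2\}$. Consequently,
\[
 \int v\sum_Rc_R\chi_R\leq\sum_Rc_R|R|\med_Rv\leq\int_0^\infty|U_\lambda|\,d\lambda\leq C_1\int v.
\]

\step{Step 2: Separation.}
Suppose first that only finitely many $c_R$ are nonzero. The sums $\sum_Rc_R\chi_R$ subject to \eqref{eq:chi} form a convex, weakly compact subset of real $L^2$. If it did not meet the closed convex set $\{\phi:\phi\leq C_1\}$, some $v\in L^2$ would separate the two sets strictly. Such a $v$ is nonnegative and satisfies $\int v\sum_Rc_R\chi_R>C_1\int v$ for every choice of the $\chi_R$. This contradicts Step~1.

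In general, we exhaust the rectangles by finite families and pass to a subsequence along which each $\chi_R$ converges weakly. The conditions \eqref{eq:chi} and the bound for each finite partial sum are preserved in the limit.
\end{proof}

For $F=(F_R)\in L^2(\T^n;\ell^2)$ define $\pi F=\sum_R\big(\fint_RF_R\big)\psi_R$.

\begin{proposition}\label{prop:lift}
We have $\|\pi F\|_2\leq\|F\|_2$ and $\|\pi F\|_{\BMO}\leq\|F\|_\infty$. Every $f\in\BMO$ can be written as $f=\pi F$ with
\[
 \|F\|_2\lesssim\|f\|_2\quad\text{and}\quad\|F\|_\infty\lesssim\|f\|_{\BMO}.
\]
Moreover, $\|f\|_2^2\lesssim\|f\|_1\|f\|_{\BMO}$.
\end{proposition}

\begin{proof}
The bounds for $\pi$ follow from $|\fint_RF_R|^2|R|\leq\int_R|F_R|^2$. Let $\|f\|_{\BMO}=1$. We apply Lemma~\ref{lem:large} to $c_R=|s_R(f)|^2$ and put $F_R=s_R(f)\chi_R$. Then $\pi F=f$ and $|F|^2\leq2\sum_Rc_R\chi_R$. The right-hand side is at most $2C_1$ and has integral $2\|f\|_2^2$.

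For $\phi\geq0$ we have $\int(Sf)^2\phi\leq\int|F|^2\cM\phi$. By duality,
\[
 \|f\|_4^2\lesssim\|F\|_4^2\leq\|F\|_2\|F\|_\infty\lesssim\|f\|_2.
\]
H\"older's inequality $\|f\|_2^3\leq\|f\|_1\|f\|_4^2$ now gives the last claim.
\end{proof}

\section{Failure of interpolation at \texorpdfstring{$H^\infty$}{H-infinity}}\label{sec:failure}

Throughout this section, $p_0$, $\theta$ and $p$ are related by \eqref{eq:p}.

\subsection{The real method}

We start with the main result. Here $L^{p,q}$ is the Lorentz space on $\T^n$.

\begin{theorem}\label{thm:real}
Let $n\geq4$, $0<p_0<\infty$ and $0<\theta<1$. There are nonzero polynomials $f_N$ on $\D^n$ of degree $\lesssim2^N$, $N\geq n$, such that for every $0<q\leq\infty$,
\begin{equation}\label{eq:main}
 \|f_N\|_{(H^{p_0},H^\infty)_{\theta,\infty}}\gtrsim N^{\frac\theta2(\lfloor n/2\rfloor-1)}\|f_N\|_{L^{p,q}}.
\end{equation}
Consequently, neither $H^p$ nor any of the spaces $H^{p_0}\cap L^{p,q}$ is contained in $(H^{p_0},H^\infty)_{\theta,\infty}$. In particular, \eqref{eq:real} fails on $\D^n$ and $(H^{p_0}(\D^n),H^\infty(\D^n))$ is not $K$-closed.
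\end{theorem}

\begin{proof}
Let $m=\lfloor n/2\rfloor\geq2$. If $n$ is odd, setting the last variable equal to zero is a contractive projection on every $H^s$. So we may assume $n=2m$. Choose $L>1/p_0$ and put
\begin{equation}\label{eq:fN}
 I_N=\{k\in\N^m:|k|=N\},\qquad M=\#I_N,\qquad\delta=2^{-N}M,\qquad f_N=\sum_{k\in I_N}B_k.
\end{equation}
Note that $M=\binom{N-1}{m-1}\simeq N^{m-1}$ and $\delta\leq1$.

\step{Step 1: The Lorentz norms.}
By Proposition~\ref{prop:synthesis}, we have $\|f_N\|_s^s\lesssim\delta$ for $s=p_0$ and for $s=2p$. Hence
\[
 |\{|f_N|>\lambda\}|\lesssim\delta\min\{\lambda^{-p_0},\lambda^{-2p}\}\qquad(\lambda>0).
\]
Since $p_0<p<2p$, this gives $\|f_N\|_{L^{p,q}}\lesssim\delta^{1/p}$ for every $q$.

\step{Step 2: The $K$-functional.}
Let $k\in I_N$. By \eqref{eq:G} and \eqref{eq:mu2}, we have $\|G_kf_N\|_\infty\lesssim1$. Keeping only the term that comes from $B_k$ in Parseval's identity, we also get $\|G_kf_N\|_2\gtrsim1$. So there is $c>0$, independent of $k$ and $N$, such that $|G_kf_N|\geq2c$ on a subset of $\T^m$ of measure at least $2c$.

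Equip $I_N\times\T^m$ with the product of counting measure and Haar measure. Then $|G_kf_N(y)|\geq2c$ on a set of measure at least $2cM$. Let $f_N=h+g$ with $h\in H^{p_0}$ and $g\in H^\infty$. At least one of the inequalities
\[
 |G_kh(y)|\geq c,\qquad|G_kg(y)|\geq c
\]
holds on a set of measure at least $cM$. In the first case \eqref{eq:trace-s} gives $\|h\|_{p_0}^{p_0}\gtrsim2^{-N}M=\delta$. In the second case \eqref{eq:trace-inf} gives $\|g\|_\infty^2\gtrsim M$. Therefore
\[
 K(t,f_N;H^{p_0},H^\infty)\gtrsim\min\{\delta^{1/p_0},tM^{1/2}\}\qquad(t>0).
\]

\step{Step 3: Conclusion.}
For $t=\delta^{1/p_0}M^{-1/2}$ we obtain
\[
 \|f_N\|_{(H^{p_0},H^\infty)_{\theta,\infty}}\gtrsim t^{-\theta}\delta^{1/p_0}=\delta^{1/p}M^{\theta/2}.
\]
Together with Step~1 this proves \eqref{eq:main}. By the closed graph theorem, any of the inclusions in question would be continuous, which contradicts \eqref{eq:main} as $N\to\infty$. Finally, $(L^{p_0},L^\infty)_{\theta,p}=L^p$, so $K$-closedness would imply $H^p\subset(H^{p_0},H^\infty)_{\theta,p}$.
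\end{proof}

The loss in \eqref{eq:main} is only logarithmic in the degree. Still, it cannot be repaired by assuming more integrability.

\begin{theorem}\label{thm:flat}
Let $n\geq4$ and $s<\infty$. There is $C_s$ such that for every $\varepsilon>0$ some polynomial $f$ on $\D^n$ satisfies
\[
 \|f\|_2=1,\qquad\|f\|_s\leq C_s,\qquad\Big|\int_{\T^n}g\bar f\Big|\leq\varepsilon\|g\|_\infty\quad\text{for all }g\in H^\infty.
\]
Consequently, $H^s\not\subset(H^{p_0},H^\infty)_{\theta,\infty}$ for all $1<p_0<\infty$ and $0<\theta<1$.
\end{theorem}

\begin{proof}
We may assume that $n=2m$ and that $s\geq4$ is an even integer. We use \eqref{eq:fN} with $L=1$.

\step{Step 1: One copy of $f_N$.}
The functions $B_k$ have disjoint spectra and $\|B_k\|_2^2=2^{-|k|}$. Thus $\|f_N\|_2^2=\delta$. Moreover, $f_N(0)=0$, and $\|f_N\|_s^s\lesssim\delta$ by Proposition~\ref{prop:synthesis}. For $g\in H^\infty$, the number $2^{|k|}\int g\overline{B_k}$ is the coefficient of $z_1^{l_{k_1}}\cdots z_m^{l_{k_m}}$ in $\tr g$. By the inequalities of Cauchy--Schwarz and Bessel,
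\begin{equation}\label{eq:pair}
 \Big|\int g\overline{f_N}\Big|\leq2^{-N}M^{1/2}\|g\|_\infty=\delta M^{-1/2}\|g\|_\infty.
\end{equation}
For $a\in\N$ let $f_N^{(a)}$ arise from $f_N$ by raising each variable to the power $a$. Averaging $g$ over all rotations of the variables by $a$-th roots of unity shows that \eqref{eq:pair} also holds for $f_N^{(a)}$.

\step{Step 2: Many copies.}
Let $J=\lceil1/\delta\rceil$, so that $1\leq J\delta\leq2$. Fix an integer $A>s2^N$ and put
\[
 f=(J\delta)^{-1/2}\sum_{i=0}^{J-1}f_N^{(A^i)}.
\]
A relation $\sum_iA^i\xi_i=0$ with $\xi_i\in\Z^n$ and $|\xi_i|_\infty<A$ forces all $\xi_i$ to vanish. Expanding $|f|^2$ and $|f|^s$, we see that their integrals are the same as if the summands were independent copies of $f_N$. Hence $\|f\|_2=1$. For independent copies with mean zero, Rosenthal's inequality \cite{Rosenthal} gives
\[
 \|f\|_s\lesssim(J\|f_N\|_2^2)^{1/2}+(J\|f_N\|_s^s)^{1/s}\lesssim1.
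\]
By Step~1, we have $|\int g\bar f|\leq(2/M)^{1/2}\|g\|_\infty$. This proves the first claim if $N$ is large.

\step{Step 3: The interpolation spaces.}
Increasing $s$, we may assume that it exceeds the conjugate exponent of $p_0$. If $f=h+g$, then pairing with $f$ gives $1\leq C_s\|h\|_{p_0}+\varepsilon\|g\|_\infty$. Thus $\|f\|_{(H^{p_0},H^\infty)_{\theta,\infty}}\gtrsim\varepsilon^{-\theta}$, and the closed graph theorem completes the proof.
\end{proof}

\begin{remark}
For $n=2$ and $n=3$ the set $I_N$ consists of one point, and the construction gives nothing. For $n=2$ this agrees with \cite{KX}. We do not know whether \eqref{eq:real} or $K$-closedness holds on $\D^3$.
\end{remark}

\subsection{The complex method}

\begin{theorem}\label{thm:complex}
Let $n\geq2$, $\Omega\in\{\D^n,\B_n\}$, $1\leq p_0<\infty$ and $0<\theta<1$. Then
\[
 H^p(\Omega)\not\subset[H^{p_0}(\Omega),H^\infty(\Omega)]^\theta.
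\]
Moreover, $(H^{p_0}(\Omega),H^\infty(\Omega))$ is not a Calder\'on--Mityagin couple.
\end{theorem}

\begin{proof}
We use Proposition~\ref{prop:one} and write $E=[H^{p_0}(\Omega),H^\infty(\Omega)]^\theta$. Define $q<p$ by $1/q=1/p+\theta/2$.

\step{Step 1: A function in $H^p\setminus E$.}
We interpolate the two estimates in \eqref{eq:Lambda}. Since $\ell^2$ is reflexive, the two complex methods agree on the target couple \cite[Thm.~4.3.1]{BL}. By the interpolation theorem for weighted Lebesgue spaces \cite[Thm.~5.5.3]{BL}, we obtain
\[
 \sum_k\big(2^{-\sigma k/p}|\Lambda_kh|\big)^q<\infty\qquad(h\in E).
\]
Let $a_k=k^{-1/q}2^{\sigma k/p}$. By \eqref{eq:P}, the series $f=\sum_ka_kP_k$ converges in $H^p$. As $\Lambda_kf=a_k$, we have $f\notin E$.

\step{Step 2: A function in $E$ with a larger $K$-functional.}
Partition the circle into arcs of measure $(2^\sigma-1)2^{-\sigma k}$, $k\in\N$. Let $\phi\in H^p(\D)$ be the outer function with modulus $a_k$ on the $k$-th arc. Let $I$ be an inner function on $\Omega$ with $I(0)=0$. On the polydisc we can take $I=z_1$, and on the ball such a function exists by \cite{Aleksandrov}. It maps the boundary measure to Haar measure on the circle, so composition with $I$ is an isometry from $H^s(\D)$ into $H^s(\Omega)$ for every $s$. By Jones's identity \eqref{eq:complex} on the disc, $f'=\phi\circ I$ belongs to $E$.

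We have $\|P_k\|_{p_0}\lesssim2^{-\sigma k/p_0}$ and $\|P_k\|_\infty=1$. The sequence $a_k$ grows geometrically, and $a_k2^{-\sigma k/p_0}$ decays geometrically. Hence
\begin{align*}
 K(t,f;H^{p_0},H^\infty)&\lesssim\sum_ka_k\min\{2^{-\sigma k/p_0},t\}\lesssim\sup_ka_k\min\{2^{-\sigma k/p_0},t\}\\
 &\lesssim K(t,f';L^{p_0},L^\infty)\leq K(t,f';H^{p_0},H^\infty).
\end{align*}
In a Calder\'on--Mityagin couple, some operator bounded on both spaces would map $f'$ to $f$. It would preserve $E$, which contradicts Step~1.
\end{proof}

\section{Calder\'on--Mityagin couples}\label{sec:CM}

In this section a \emph{basic couple} is one of the four couples $\bar X=(X_0,X_1)$ on $\T^n$ with
\[
 X_0\in\{L^1,\cH^1\},\qquad X_1\in\{L^\infty,\BMO\}.
\]
The space $X_1$ is dense in $X_0$, and its unit ball is closed in $X_0$ by Fatou's lemma. The relations $Y_1=X_0^*$ and $Y_0^*=X_1$ define another basic couple $\bar Y$. Both dualities extend the pairing $\langle f,y\rangle=\int fy$. All constants depend only on $n$.

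\begin{theorem}\label{thm:CM}
Let $\bar X$ and $\bar X'$ be basic couples. Suppose that $f\in X_0$ and $f'\in X_0'$ satisfy
\[
 K(t,f';\bar X')\leq K(t,f;\bar X)\qquad(t>0).
\]
Then there is a linear operator $T$ with $Tf=f'$ and $\|T\|_{X_i\to X_i'}\lesssim1$ for $i=0,1$. In particular, every basic couple is a Calder\'on--Mityagin couple.
\end{theorem}

The proof needs two lemmas. The first places $L^2$ in the middle of each basic couple.

\begin{lemma}\label{lem:middle}
For every basic couple and every $t>0$ we have
\begin{align}
 K(t,f;\bar X)&\simeq\sup\{|\langle f,y\rangle|:\|y\|_{Y_1}\leq1,\ \|y\|_{Y_0}\leq t\}&&(f\in X_0),\label{eq:dual}\\
 \|f\|_2^2&\lesssim\|f\|_{X_0}\|f\|_{X_1}&&(f\in X_1),\label{eq:J}\\
 K(t,f;\bar X)&\lesssim t^{1/2}\|f\|_2&&(f\in L^2).\label{eq:K}
\end{align}
\end{lemma}

\begin{proof}
The functional $K(t,\cdot\,;\bar X)$ is an equivalent norm on $X_0$. Its dual unit ball consists of the functionals of norm at most $1$ on $X_0$ and at most $t$ on $X_1$. These are given by elements $y\in Y_1\subset Y_0$, and the two norms are comparable to $\|y\|_{Y_1}$ and $\|y\|_{Y_0}$. This proves \eqref{eq:dual}. Estimate \eqref{eq:J} is contained in Proposition~\ref{prop:lift}. Finally, \eqref{eq:K} follows from \eqref{eq:dual} and from \eqref{eq:J} for $\bar Y$.
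\end{proof}

The second lemma separates the members of a sequence in $X_1$. For such a sequence, let $W(u_k)$ be the supremum of $\|\sum_kc_ku_k\|_{X_1}$ over all finitely supported scalar sequences with $|c_k|\leq1$.

\begin{lemma}\label{lem:separate}
There are $\rho_0,C_0\geq4$ with the following property. Let $\bar X$ be a basic couple, and let $t_0,t_1,\dots$ be a finite or infinite sequence of positive numbers with $t_{k+1}\leq t_k/\rho_0$. If $\|x_k\|_{X_1}\leq1$ and $\|x_k\|_{X_0}\leq t_k$, then $x_k=u_k+h_k$ with
\[
 W(u_k)\leq C_0,\qquad\|h_k\|_{X_1}\leq C_0,\qquad\|h_k\|_{X_0}\leq C_0t_{k+1}.
\]
If there is a last index $k$, we read $t_{k+1}=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:J}, it suffices to treat sequences with
\begin{equation}\label{eq:hyp}
 \|x_k\|_{X_1}\leq1,\qquad\|x_k\|_2^2\leq t_k.
\end{equation}
The implicit constants below do not depend on $\rho_0\geq4$.

\step{Step 1: Cutting the lifted functions.}
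If $X_1=\BMO$, let $\pi$ be as in Proposition~\ref{prop:lift}. If $X_1=L^\infty$, let $\pi$ be the identity. In both cases $x_k=\pi F_k$ with $\|F_k\|_\infty\lesssim1$ and $\|F_k\|_2\lesssim t_k^{1/2}$. Put
\[
 A_k=\Big\{\sum_{j>k}|F_j|>1\Big\}.
\]
Chebyshev's inequality gives $|A_k|\lesssim(\sum_{j>k}t_j^{1/2})^2\lesssim t_{k+1}$. At a given point, let $k$ be the first index for which the point is not in $A_k$, if there is one. Then $\sum_j|F_j|\one_{A_j^c}\leq|F_k|+1\lesssim1$ at this point. Therefore $u_k'=\pi(F_k\one_{A_k^c})$ satisfies $W(u_k')\lesssim1$. For $z_k=\pi(F_k\one_{A_k})$ we have
\[
 \|z_k\|_{X_1}\lesssim1,\qquad\|z_k\|_2^2\lesssim t_{k+1}.
\]

\step{Step 2: Iteration.}
We apply \eqref{eq:K} to $z_k$, with $t$ a fixed large multiple of $t_{k+1}$. This gives $z_k=h_k'+r_k$ with
\[
 \|h_k'\|_{X_0}\lesssim t_{k+1},\qquad\|r_k\|_{X_1}\leq\tfrac12.
\]
Then $\|h_k'\|_{X_1}\lesssim1$, and \eqref{eq:J} yields $\|h_k'\|_2^2\lesssim t_{k+1}$. Hence $\|r_k\|_2^2\lesssim t_{k+1}\leq t_k/\rho_0$. If $\rho_0$ is large enough, the sequence $(2r_k)$ again satisfies \eqref{eq:hyp}. We repeat the decomposition $x_k=u_k'+h_k'+r_k$ with the remainders and sum the resulting geometric series.
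\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
We may assume $f\neq0$. Put $\omega(t)=K(t,f;\bar X)$. This function is continuous and nondecreasing, $\omega(t)/t$ is nonincreasing, and $\omega(0+)=0$ by density. Let $\rho\geq\max\{\rho_0,2C_0\}$ be a large constant, to be fixed in Step~3.

\step{Step 1: Discretization.}
Put $t_0=1$. Given $t_k$, write $\omega_k=\omega(t_k)$ and $\lambda_k=\omega_k/t_k$. Let $t_{k+1}$ be the largest $t<t_k$ with
\[
 \omega(t)\leq\omega_k/\rho\qquad\text{and}\qquad\omega(t)/t\geq\rho\lambda_k.
\]
Then $t_{k+1}\leq t_k/\rho^2$, and one of the two conditions is an equality at $t_{k+1}$. If there is no such $t$, the sequence stops at $k$, and $\omega(t)\leq\rho\lambda_kt$ for all $t$. In that case $\|f'\|_{X_1'}\leq2\rho\lambda_k$, because the unit ball of $X_1'$ is closed in $X_0'$.

For $k\geq1$ there is a splitting $f'=a_k+b_k$ with
\[
 \|a_k\|_{X_0'}\leq2\rho\omega_k,\qquad\|b_k\|_{X_1'}\leq2\rho\lambda_{k-1}.
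\]
Indeed, take a nearly optimal splitting at $t_{k-1}$ if $\omega_k=\omega_{k-1}/\rho$, and at $t_k$ if $\lambda_k=\rho\lambda_{k-1}$. Put $a_0=f'$ and $b_0=0$, and note that $\|a_0\|_{X_0'}\lesssim\omega_0$. If the sequence stops at $k$, put $a_{k+1}=0$ and $b_{k+1}=f'$. With $\lambda_kx_k=a_k-a_{k+1}=b_{k+1}-b_k$ we obtain
\begin{equation}\label{eq:series}
 f'=\sum_k\lambda_kx_k,\qquad\|x_k\|_{X_1'}\leq A,\qquad\|x_k\|_{X_0'}\leq At_k,
\end{equation}
for some $A\lesssim\rho$. The series converges absolutely in $X_0'$, since $\sum_k\omega_k<\infty$.

\step{Step 2: Separating the pieces of $f'$.}
Lemma~\ref{lem:separate} gives $x_k=u_k+h_k$ with $W(u_k)\leq C_0A$ and $\|u_k\|_{X_0'}\leq(1+C_0)At_k$. We shift the remainder by one index:
\[
 \sum_k\lambda_kh_k=\sum_k\lambda_{k+1}\Big(\frac{\lambda_k}{\lambda_{k+1}}h_k\Big).
\]
A last index, if there is one, contributes nothing. As $\lambda_k/\lambda_{k+1}\leq1/\rho$, this is a series as in \eqref{eq:series} with $A$ replaced by $C_0A/\rho\leq A/2$. By iteration,
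\begin{equation}\label{eq:U}
 f'=\sum_k\lambda_kU_k,\qquad W(U_k)\lesssim\rho,\qquad\|U_k\|_{X_0'}\lesssim\rho t_k.
\end{equation}

\step{Step 3: Separating functionals for $f$.}
By \eqref{eq:dual}, there are $c>0$ and $y_k\in Y_1$ with
\[
 \|y_k\|_{Y_1}\leq1,\qquad\|y_k\|_{Y_0}\leq t_k,\qquad|\langle f,y_k\rangle|\geq2c\omega_k.
\]
Lemma~\ref{lem:separate} for $\bar Y$ gives $y_k=v_k+\tilde h_k$. By \eqref{eq:dual} again, $|\langle f,\tilde h_k\rangle|\lesssim\omega_{k+1}\leq\omega_k/\rho$, and $\tilde h_k=0$ for a last index. We now fix $\rho$ so large that $|\langle f,v_k\rangle|\geq c\omega_k$. From $W(v_k)\leq C_0$ and $\|v_k\|_{Y_0}\lesssim t_k$ we get
\begin{equation}\label{eq:v}
 \sum_k|\langle x,v_k\rangle|\lesssim\|x\|_{X_0},\qquad|\langle x,v_k\rangle|\lesssim t_k\|x\|_{X_1}.
\end{equation}

\step{Step 4: The operator.}
For $x\in X_0$ define
\[
 Tx=\sum_k\frac{\langle x,v_k\rangle}{\langle f,v_k\rangle}\lambda_kU_k.
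\]
By \eqref{eq:U} and \eqref{eq:v}, the series converges absolutely in $X_0'$, with $\|Tx\|_{X_0'}\lesssim\|x\|_{X_0}$ and $Tf=f'$. If $x\in X_1$, the coefficient of $U_k$ is at most a constant times $t_k\lambda_k\omega_k^{-1}\|x\|_{X_1}=\|x\|_{X_1}$. So all partial sums have $X_1'$ norm $\lesssim\|x\|_{X_1}$. The same holds for $Tx$, since the unit ball of $X_1'$ is closed in $X_0'$.
\end{proof}

We conclude with the holomorphic case. Let $\BMOA(\D^n)=\BMO\cap H^1(\D^n)$, with the norm of $\BMO$.

\begin{corollary}\label{cor:BMOA}
For every $n$, the couple $(H^1(\D^n),\BMOA(\D^n))$ is a Calder\'on--Mityagin couple.
\end{corollary}

\begin{proof}
The Riesz projection $P$ is bounded on $\cH^1$ and, by duality, on $\BMO$. Its ranges are $H^1(\D^n)$ and $\BMOA(\D^n)$. Hence the $K$-functional of this couple is equivalent to that of $(\cH^1,\BMO)$ on holomorphic functions. If $K(t,f')\leq K(t,f)$ for all $t$, Theorem~\ref{thm:CM} provides a bounded operator $T$ on $(\cH^1,\BMO)$ with $Tf=f'$. Then $PT$ has the required properties.
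\end{proof}

\end{document}
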